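\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\zz}{{\zeta\bar\zeta}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\title{Interior \(C^{1,1}\) Estimates for the Pluricomplex Green Function on
Weakly Pseudoconvex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
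We prove that the pluricomplex Green function of every bounded pseudoconvex
domain with smooth boundary is locally \(C^{1,1}\) away from its pole. No
assumption is made on the Levi form, the type, or the Diederich--Forn\ae ss
index. Second variations along complex affine vector fields reduce the logarithm
of the real Hessian to the logarithm of the boundary gradient, which need not be
bounded. We control the latter by a barrier built from translates of the Green
function along almost normal holomorphic vector fields. As an application, the
Azukawa indicatrix has \(C^{1,1}\) boundary.
\end{abstract}

\section{Introduction}

Let \(\Omega\subset\C^n\), \(n\ge2\), be a bounded domain containing the origin.
Its pluricomplex Green function with pole at \(0\) is
\[
 g_\Omega=\sup\{v\in\operatorname{PSH}(\Omega):\ v<0,\ \
 v\le\log|z|+O(1)\text{ as }z\to0\}.
\]
When \(\Omega\) is hyperconvex, \(g_\Omega\) is continuous on
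\(\overline\Omega\setminus\{0\}\) and solves
\[
\begin{cases}
 (dd^cg_\Omega)^n=0&\text{in }\Omega\setminus\{0\},\\
 g_\Omega=0&\text{on }\partial\Omega,\\
 g_\Omega=\log|z|+O(1)&\text{as }z\to0;
\end{cases}
\]
see \cite{Klimek,Demailly}. Our main result is as follows.

\begin{theorem}\label{thm:main}
Let \(\Omega\) be a bounded pseudoconvex domain with \(C^\infty\) boundary and
\(0\in\Omega\). Then \(g_\Omega\in C^{1,1}_{\mathrm{loc}}(\Omega\setminus\{0\})\).
Moreover, for every compact set \(\Sigma\subset\Omega\) there is a constant
\(C\) such that
\[
 |Dg_\Omega(z)|\le C|z|^{-1},\qquad |D^2g_\Omega(z)|\le C|z|^{-2}
 \qquad\text{for a.e. }z\in\Sigma .
\]
\end{theorem}

Here \(D\) and \(D^2\) are the real gradient and the real Hessian. Some boundary
regularity is necessary, as the Green function
\(\max(\log|z_1|,\log|z_2|)\) of the bidisc shows.

Lempert \cite{Lempert} proved that \(g_\Omega\) is smooth off the pole if
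\(\Omega\) is smooth and strongly convex. For strongly pseudoconvex domains,
Guan \cite{Guan,GuanC} obtained \(C^{1,\alpha}\) regularity and B\l ocki
\cite{Blocki00,Blocki01} obtained \(C^{1,1}\) regularity. Bedford and Demailly
\cite{BD} showed that \(C^2\) regularity up to the boundary can fail in this
class. Gao, Ma, Yu and Zhang \cite{GMYZ} recently gave another proof of
B\l ocki's theorem and treated complex Hessian equations as well. These
\(C^{1,1}\) estimates rest on second order estimates at the boundary, which
require a nondegenerate Levi form.

Much less is known for weakly pseudoconvex domains. The barriers of Diederich
and Forn\ae ss \cite{DF} give H\"older continuity with a possibly small
exponent; see \cite{Herbort} for domains of finite type. B\l ocki
\cite{Blocki00,Blocki01} proved Lipschitz continuity when \(\Omega\) carries a
negative plurisubharmonic function bounded below by
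\(-C\dist(\cdot,\partial\Omega)\). This condition is also necessary for a
Lipschitz bound up to the boundary \cite{NPT}. For general smooth data,
\(C^{1,1}\) regularity up to a weakly pseudoconvex boundary fails \cite{BM}.
To our knowledge, even the local Lipschitz continuity contained in
Theorem~\ref{thm:main} was open. The theorem applies in particular to the worm
domains \cite{DFworm}, whose Diederich--Forn\ae ss index can be arbitrarily small.

The estimate at the pole has the following consequence for the Azukawa metric
\(A_\Omega(\xi)=\limsup_{\tau\to0}|\tau|^{-1}\exp g_\Omega(\tau\xi)\).

\begin{corollary}\label{cor:azukawa}
Under the assumptions of Theorem~\ref{thm:main},
\(A_\Omega\in C^{1,1}_{\mathrm{loc}}(\C^n\setminus\{0\})\), and the indicatrix
\(\{A_\Omega<1\}\) has \(C^{1,1}\) boundary.
\end{corollary}

By \cite{DF}, \(\Omega\) has a smooth defining function \(\rho\) such that
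\(-(-\rho)^{\gamma_0}\) is strictly plurisubharmonic in \(\Omega\) for some
\(\gamma_0>0\). For small \(t>0\) the domains \(\Omega_t=\{\rho<-t\}\) are
strongly pseudoconvex, and \(g_{\Omega_t}\) decreases to \(g_\Omega\) as
\(t\to0\). Thus Theorem~\ref{thm:main} follows from the next estimate.

\begin{theorem}\label{thm:uniform}
For every compact set \(\Sigma\subset\Omega\) there is a constant \(C\) such
that, for all small \(t>0\),
\[
 |z|\,|Dg_{\Omega_t}|+|z|^2|D^2g_{\Omega_t}|\le C\qquad\text{a.e. in }\Sigma .
\]
\end{theorem}

We describe the proof. As in \cite{GMYZ}, we differentiate the equation twice
along complex affine vector fields and use the concavity of \(\log\det\). Our
fields depend on the first and second derivatives of the solution. They produce
a subsolution of the linearized equation which dominates the logarithm of the
Hessian, and whose boundary values involve only the logarithm of the gradient.
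The boundary gradient need not stay bounded as \(t\to0\), and the main work is
to show that its logarithm has a bounded effect in the interior. For this we
prove that near the boundary the Green function is almost monotone in all inward
directions of the complex normal line. Differences of its normal translates
then give a barrier. The barrier yields an interior H\"older estimate with
exponent close to one, and a Hessian bound that is polynomial in the interior
gradient. Interpolation between the two closes the argument.

Several ingredients have classical antecedents. The form \(\alpha\) in
Section~\ref{sec:fields} is D'Angelo's form, and \eqref{eq:logs} is a
quantitative version of the fact, due to Boas and Straube \cite{BS}, that it is
closed on the Levi null space. The choice of vector fields in
Section~\ref{sec:hessian} is motivated by the holomorphicity of \(\partial u\)
along Monge--Amp\`ere leaves \cite{BK} and by Krylov's quasiderivatives
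\cite{Krylov}. The function \(\Phi\) in Section~\ref{sec:barrier} is of the type
used for conjugate function inequalities \cite{Pich}.

Section~\ref{sec:fields} constructs the almost normal vector fields, and
Section~\ref{sec:normal} studies the Green function along them. The barrier and
the H\"older estimate are obtained in Section~\ref{sec:barrier}.
Section~\ref{sec:hessian} contains the real Hessian estimate and the proofs of
the results above.

\section{Holomorphic Vector Fields near the Boundary}\label{sec:fields}

From now on we work in \(\Omega_t\) and write
\[
 g=g_{\Omega_t},\qquad y=-g,\qquad d=-\rho-t .
\]
Functions written without an argument are evaluated at \(z\), and
\(p\cdot\xi=\sum p_j\xi_j\). Constants \(C,c>0\), the constants in
\(O(\cdot)\), and the meaning of ``\(d\) small'' are independent of \(t\).

We use the following approximation. It is due to Guan \cite{Guan,GuanC}; see
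also \cite{Blocki00}, and \cite[Proposition 3.1]{GMYZ} for the bound on
\(D^2u\). For small \(\eps>0\) there are smooth strictly plurisubharmonic
functions \(u=u^\eps\) on \(\overline{\Omega_t}\setminus B_\eps\) with
\begin{equation}\label{eq:guan}
 \det(u_{i\bar j})=\eps,\qquad u|_{\partial\Omega_t}=0,\qquad
 \bigl|u-\log|z|\bigr|+|z||Du|+|z|^2|D^2u|\le C_t .
\end{equation}
As \(\eps\to0\) they converge to \(g\) locally uniformly on
\(\overline{\Omega_t}\setminus\{0\}\), and hence locally in \(C^1\). The
constant \(C_t\) depends on \(t\) but not on \(\eps\). Below, \(C_t\) may also
depend on any parameter fixed before \(\eps\), which is always chosen last.

We first decompose the complex Hessian of \(d\) in a two-sided neighborhood
\(\{|d|\le d_0\}\) of \(\partial\Omega_t\). Let
\(N=\overline{\partial d}/|\partial d|^2\). For \(X\in\C^n\) put
\(a=\partial d\cdot X\) and \(X'=X-aN\). Let \(\ell=\ell(z,X)\) be the value of
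the Hermitian form \(X\mapsto-d_{X'\bar X'}\) at the boundary point nearest to
\(z\). By pseudoconvexity, \(\ell\ge0\) on both sides of the boundary. We have
\(d_{X'\bar X'}=-\ell+d\,q\) for a smooth Hermitian form \(q\). With the linear
form \(\alpha=d_{X'\bar N}+\frac12a\,d_{N\bar N}\), we get
\begin{equation}\label{eq:decomp}
 d_{X\bar X}=-\ell+d\,q+\alpha\bar a+\bar\alpha a .
\end{equation}
The coefficients of these forms are bounded in \(C^2\), uniformly in \(t\).

For \(0<d\le d_0\) and \(|X|=1\), set
\[
 \sigma=\frac ad-\alpha,\qquad Q=1+|\sigma|^2+\frac\ell d,\qquad
 E=\sqrt\ell+|a|+d .
\]
Then \(E\le C\sqrt{dQ}\), and \eqref{eq:decomp} gives
\begin{equation}\label{eq:logd}
 (\log d)_X=\alpha+\sigma,\qquad
 (\log d)_{X\bar X}=q+|\alpha|^2-|\sigma|^2-\ell/d .
\end{equation}
For a large constant \(A\), the function \(\chi=\log d-A|z|^2\) therefore
satisfies \(\chi_{X\bar X}\le-Q\) and \(|\chi_X|^2\le CQ\). Fix a small
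\(\gamma\in(0,1/8]\) and put \(\eta=e^{\gamma\chi}\), which is comparable to
\(d^\gamma\). Then \(\eta^4\) is plurisuperharmonic, and
\begin{equation}\label{eq:eta}
 \eta_{X\bar X}\le-\tfrac\gamma2\eta Q,\qquad |\eta_X|\le C\eta\sqrt Q,\qquad
 E\le C\eta^2\sqrt Q .
\end{equation}

Since \(g-\log|z|\) is bounded uniformly in \(t\), Hopf's lemma and comparison
with \(-C\eta^4\) give the first of the estimates
\begin{equation}\label{eq:basic}
 c\,d\le y\le C\eta^4,\qquad |g(z)-g(z')|\le C|z-z'|^{4\gamma}
 \qquad\text{in }\{0<d\le d_0\}.
\end{equation}
The second follows by the perturbation argument of \cite{Blocki00}. If \(B\) is
a small matrix, the maximum of \(g\) and \(g(z+Bz)-C\|B\|^{4\gamma}\) equals
\(g\) near \(\{d=C\|B\|\}\), for suitable constants. Extended by \(g\), it is a
competitor in the definition of \(g\). Thus
\(g(z+Bz)\le g(z)+C\|B\|^{4\gamma}\), and we choose \(B\) with \(Bz=z'-z\).

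For \(\xi\in\C^n\) let \(s=s(z,\xi)=\partial d\cdot\xi\), so that
\(d(z+\xi)=d+2\re s+O(|\xi|^2)\). For \(s\ne0\) define
\[
 T(z,\xi)=\log\frac{|\xi|}{A_1|s|}-A_1|z|^2+\eta,\qquad
 \|\xi\|=|s|\,e^{A_2|z|^2-\eta},
\]
where \(A_1,A_2\) are large constants. For \(j\in\{0,1\}\) and
\(0<\delta\le1/2\), consider the cones
\[
 \cC_j(\delta)=\{(z,\xi):\ 0<d\le d_0,\ \ s\ne0,\ \ T\le j,\ \
 |\arg s|\le\delta-\eta\}.
\]
They contain \((z,N)\) when \(\eta\le\delta\). Where \(T\le1\), the quantities
\(|\xi|\), \(|s|\) and \(\|\xi\|\) are comparable. The next lemma shows that the
cones have holomorphic sections over every small complex disc.

\begin{lemma}\label{lem:curve}
One can choose \(A_1,A_2,d_0\) so that the following holds. Let
\((z,\xi)\in\cC_j(\delta)\) with \(d<d_0\) and \(\eta<\delta\), and let
\(|X|=1\). There is a holomorphic map \(\xi(\zeta)\) with \(\xi(0)=\xi\) such
that \((z+\zeta X,\xi(\zeta))\in\cC_j(\delta)\) for small \(\zeta\in\C\). Along
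this curve, at \(\zeta=0\),
\begin{equation}\label{eq:curve}
 |\xi_\zeta|\le C\sqrt Q\,|\xi|,\qquad
 \Bigl(\frac d{|s|}\Bigr)_\zz\le C\eta Q\,\frac d{|s|},\qquad
 (\log\|\xi\|)_\zz\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Consider first any holomorphic \(\xi(\zeta)\), and put
\(\dot\xi=\xi_\zeta(0)\). Polarizing \eqref{eq:decomp} and applying the
Cauchy--Schwarz inequality to \(\ell\), we find
\[
 s_{\bar\zeta}=d_{\xi\bar X}=\bar\alpha s+O(E|\xi|).
\]
Next apply \eqref{eq:decomp} to the vector \(X+\tau\dot\xi\) at the point
\(z+\tau\xi\). If \(F(\zeta,\tau)=d(z+\zeta X+\tau\xi(\zeta))\), then the left
side is \(F_\zz\), while \(a=F_\zeta\). Also \(F_\tau=s\) at \(\tau=0\). Since
\(\ell\) is nonnegative and \(C^2\) on a two-sided neighborhood, its
\(\tau\)-derivative is \(O(\sqrt\ell\,(|\xi|+|\dot\xi|))\). Applying
\(\partial/\partial\tau\) at \(\tau=0\) thus gives
\[
 s_\zz=qs+\alpha s_{\bar\zeta}+\bar\alpha s_\zeta
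 +O\bigl(E(|\xi|+|\dot\xi|)\bigr).
\]
Take \(\dot\xi=\mu_0N+\mu\xi'\), where \(\xi'=\xi-sN\) and
\(\mu_0=\alpha s-d_{\xi X}=O(|\xi|)\). For every \(\mu\in\C\) we have
\(s_\zeta=\alpha s\). As long as \(\mu=O(\sqrt Q)\), it follows that
\begin{equation}\label{eq:logs}
 (\log s)_\zeta=\alpha,\qquad
 (\log s)_{\bar\zeta}=\bar\alpha+O(\eta^2\sqrt Q),\qquad
 (\log s)_\zz=q+|\alpha|^2+O(\eta^2Q).
\end{equation}
Note that \(q+|\alpha|^2\) is real. The error constants here depend on \(A_1\).
In the next paragraph we denote such constants by \(C'\), and \(C\) does not
depend on \(A_1\).

If \(T<j\), take \(\mu=0\). If \(T=j\), then \(|s|\le2|\xi|/A_1\), so
\(|\xi'|\ge|\xi|/2\). Since \(\xi'\perp N\), we can choose \(\mu\) so that
\(T_\zeta=0\), and this choice satisfies \(|\mu|\le CA_1+C'\eta\sqrt Q\). From
\(\dot\xi-\mu\xi=(\mu_0-\mu s)N\) we get
\[
 (\log|\xi|)_\zz\le\frac{|\dot\xi-\mu\xi|^2}{2|\xi|^2}\le C+C'\eta^2Q .
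\]
Hence \(T_\zz\le C-A_1+C'\eta^2Q-\frac\gamma2\eta Q<0\), if we take \(A_1\)
large and then \(d_0\) small. Adding a suitable multiple of \(\zeta^2\xi'\) to
\(\xi(\zeta)\) makes \(T_{\zeta\zeta}=0\) and does not affect
\eqref{eq:logs}. So \(T\le j\) near \(\zeta=0\).

Suppose now that \(\pm\arg s+\eta=\delta\) at \(\zeta=0\). This happens for at
most one sign, because \(\eta<\delta\). By \eqref{eq:eta} and \eqref{eq:logs},
\[
 (\pm\arg s+\eta)_\zeta=O(\eta\sqrt Q),\qquad (\pm\arg s+\eta)_\zz<0 .
\]
Multiply \(\xi(\zeta)\) by \(\exp(c_1\zeta+c_2\zeta^2)\), with
\(c_1=O(\eta\sqrt Q)\), so as to remove the harmonic terms of degrees one and
two from \(\pm\arg s+\eta\). This does not change \(T\), and the curve now stays
in \(\cC_j(\delta)\).

In all cases
\[
 (\log|s|)_\zeta=\alpha+O(\eta\sqrt Q),\qquad
 (\log|s|)_\zz=q+|\alpha|^2+O(\eta^2Q).
\]
By \eqref{eq:logd}, the function \(\log(d/|s|)\) has \(\zeta\)-derivative
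\(\sigma+O(\eta\sqrt Q)\) and mixed derivative at most
\(-|\sigma|^2+C\eta^2Q\). This proves the second inequality in
\eqref{eq:curve}. The third follows from \eqref{eq:eta} for large \(A_2\).
\end{proof}

\section{The Green Function along the Complex Normal}\label{sec:normal}

We use the following form of the comparison principle.

\begin{lemma}\label{lem:comp}
Let \(\cK\subset\{0<d\le d_0\}\times\C^m\), and let \(\Theta\) be a continuous
function on \(\cK\) such that \(\{\Theta\ge g(z)+\mu\}\) is compact for every
\(\mu>0\). Suppose that, for every unit vector \(X\), each point with
\(\Theta>g(z)\) lies on a holomorphic curve in \(\cK\) over
\(\zeta\mapsto z+\zeta X\) along which \(\Theta\) is subharmonic. Then
\(\Theta\le g(z)\) on \(\cK\).
\end{lemma}

\begin{proof}
Otherwise, for a small \(\mu>0\) and all small \(\eps\), the function
\(\Theta-u^\eps+\mu|z|^2\) attains its maximum at a point where \(\Theta>g\).
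Restricting to the curves gives \(u^\eps_{X\bar X}\ge\mu\) for all unit \(X\).
This contradicts \eqref{eq:guan} when \(\eps<\mu^n\).
\end{proof}

Two elementary facts will be used in both applications of this lemma. First, if
\(\delta\) is small, then
\begin{equation}\label{eq:depth}
 d(z+\xi)\ge d+c\delta|\xi|\qquad\text{when }T\le1,\quad
 |\arg s|\le\tfrac\pi2-\tfrac\delta2,\quad|\xi|\le\delta^2 .
\end{equation}
Second, let \(P(\zeta)\) be smooth and real with \(P_\zz(0)<0\), and let
\(\re\tau\ge P(0)\). Then there is a quadratic polynomial \(\tau(\zeta)\) with
\(\tau(0)=\tau\) and \(\re\tau(\zeta)\ge P(\zeta)\) near \(0\).

\begin{lemma}\label{lem:mono}
There is \(\beta\in(0,\gamma)\) such that, for small \(d\),
\[
 y(z+\xi)\ge(1-d^\beta)\,y(z)\qquad\text{when }T\le1,\quad|\xi|\le\eta^2/3,\quad
 |\arg s|\le\tfrac\pi2-d^\beta .
\]
\end{lemma}

\begin{proof}
Let \(m\) be a large constant, let \(\delta\) be small, and fix
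\(\omega\in\C\) with \(|\omega|=1\) and \(|\arg\omega|\le\frac\pi2-2\delta\).
Define
\begin{gather*}
 \cK=\{(z,\xi,\tau):\ (z,\xi)\in\cC_1(\delta),\ \ \eta\le\delta^2,\ \
 \re\tau\ge1+\delta^{-2m}\eta,\ \ |\tau^{1/2}\xi|\le\eta^2\},\\
 \Theta=\frac{g(z+\omega\xi)+\delta^2g(z+\tau^{1/2}\xi)}{1-\delta}.
\end{gather*}
By \eqref{eq:depth}, \(\Theta\) is well defined. If \(\Theta\ge g+\mu\), then
\(y\ge\mu\) and \(g(z+\omega\xi)\ge g+\mu\). So \(d\) and \(|\xi|\) are bounded
below and \(\tau\) is bounded, which gives the compactness required in
Lemma~\ref{lem:comp}.

If \(|\tau^{1/2}\xi|=\eta^2\), then \eqref{eq:basic} gives
\[
 \delta^2y(z+\tau^{1/2}\xi)\ge c\delta^2\eta^2\ge C\eta^4\ge y .
\]
If \(\eta=\delta^2\), then \(|\xi|\le\delta^m\) and
\(y\ge c\delta^{2/\gamma}\). For large \(m\) it follows that
\[
 |g(z+\omega\xi)-g(z)|\le C\delta^{4\gamma m}\le\delta y .
\]
In both cases \(\Theta\le g\). At all other points, Lemma~\ref{lem:curve} and
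the inequality \(\eta_\zz<0\) provide the required curves. Hence
\(\Theta\le g\) on \(\cK\).

Now let \(\eta\le\delta^{2m}\), \(T\le1\), \(s>0\) and \(|\xi|\le\eta^2/3\).
Put \(f(\omega')=y(z+\omega'\xi)\). We may take \(\tau=\omega_1^2\) for any
\(\omega_1\) with \(|\omega_1-2|\le1/4\), and so
\[
 (1-\delta)y\le f(\omega)+\delta^2\min_{|\omega_1-2|\le1/4}f(\omega_1).
\]
The function \(f\) is positive and superharmonic in the sector
\(|\arg\omega'|<\frac\pi2-\delta\), \(|\omega'|<3\). The point \(\omega\) is at
distance at least \(c\delta\) from the boundary of this sector. By Hopf's lemma,
\(f(\omega)\ge c\delta\min f(\omega_1)\). Therefore
\(f(\omega)\ge(1-C\delta)y\). Take \(\delta=\eta^{1/(2m)}\) and
\(\beta<\gamma/(2m)\).
\end{proof}

\begin{lemma}\label{lem:growth}
For every small \(\delta>0\), and for \(d\) small depending on \(\delta\),
\[
 y(z+\xi)\ge\tfrac32\,y(z)\qquad\text{when }T\le1,\quad|\xi|\le\eta^2,\quad
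 s\text{ is real},\quad s\ge d^{1-5\delta}.
\]
\end{lemma}

\begin{proof}
Let \(P=(d/|s|)^{1-\delta}\eta^\delta\). For a large constant \(K\), define
\begin{gather*}
 \cK=\{(z,\xi,\tau):\ (z,\xi)\in\cC_1(\delta),\ \ \eta\le\delta^2,\ \
 \re\tau\ge P,\ \ |\tau^{1-\delta}\xi|\le\eta^2\},\\
 \Theta=\tfrac12\,g(z+\tau^{1-\delta}\xi)-K\re\tau .
\end{gather*}
Since \(|\arg(\tau^{1-\delta}s)|\le\frac\pi2-\frac\delta2\), \eqref{eq:depth}
applies and \(\Theta\) is well defined. On \(\cK\) we have
\(P^{1-\delta}|\xi|\le\eta^2\), and the left side is homogeneous of positive
degree in \(\xi\). Thus, wherever \(d\) is bounded below, \(|\xi|\) is bounded
above and \(P\) is bounded below. On \(\{\Theta\ge g+\mu\}\) we have
\(y\ge\mu\) and \(P\le\re\tau\le C\). So \(|\xi|\) is also bounded below there,
\(\tau\) is bounded, and this set is compact.

If \(\eta=\delta^2\), the lower bound for \(P\) gives \(\Theta\le g\) once
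\(K=K(\delta)\) is large. If \(|\tau^{1-\delta}\xi|=\eta^2\), then
\(y(z+\tau^{1-\delta}\xi)\ge c\delta\eta^2\ge2y\), and again \(\Theta\le g\).
At the other points we use the curves of Lemma~\ref{lem:curve}. By
\eqref{eq:eta}, \eqref{eq:curve} and the concavity of the weighted geometric
mean,
\[
 P_\zz\le(C\eta-\gamma\delta/2)\,QP<0 .
\]
So Lemma~\ref{lem:comp} applies, and \(\Theta\le g\) on \(\cK\).

Given \(\xi\) as in the statement, take \(\tau=d^2\) and apply this to
\((z,\tau^{\delta-1}\xi,\tau)\). This point belongs to \(\cK\), because there
\(P\le d^{(2+3\delta)(1-\delta)}\le d^2\). We obtain
\(y\le\frac12y(z+\xi)+Kd^2\), and \(Kd^2\le y/4\) for small \(d\).
\end{proof}

The two lemmas show that normal increments of \(y\) are nearly proportional to
their length.

\begin{proposition}\label{prop:normal}
Let \(\nu>0\), and let \(d\) be small depending on \(\nu\). Suppose that
\(T(z,\xi)\le0\), \(|\arg s|\le1\) and \(\vartheta=|s|/d\le1\). Then
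\begin{align}
 y(z+\xi)&\ge(1-2d^\beta+d^\nu\vartheta)\,y(z),\label{eq:lower}\\
 y(z+\xi)&\le(1+C\vartheta)\,y(z)\qquad\text{if }d^\beta\le\vartheta\le c.
 \label{eq:upper}
\end{align}
\end{proposition}

\begin{proof}
We may assume that \(\delta=\nu/8\) is small. Write \(\xi=\omega_0\xi_0\) with
\(s(z,\xi_0)=d\), so that \(|\omega_0|=\vartheta\). Put
\(f(\omega)=y(z+\omega\xi_0)/y(z)\) and \(R=d^{-5\delta}\).

By Lemma~\ref{lem:mono}, the superharmonic function \(f-1+d^\beta\) is
nonnegative in the sector \(|\arg\omega|<\pi/(2+2\delta)\), \(|\omega|<3R\). By
Lemma~\ref{lem:growth}, it is at least \(1/2\) on the segment \([R,2R]\).
Comparison with the harmonic measure of this segment gives
\[
 f(\omega_0)\ge1-d^\beta+c_\delta(\vartheta/R)^{1+\delta}.
\]
If \(\vartheta\ge d^\beta\), the last term is at least \(d^\nu\vartheta\). If
\(\vartheta\le d^\beta\), then \(d^\nu\vartheta\le d^\beta\). This proves
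\eqref{eq:lower}.

For \eqref{eq:upper}, note that \(f\) is positive and superharmonic in
\(|\omega|<1/4\). At the point \(z_1=z+\xi\) we have \(d\le d(z_1)\le2d\),
\(T(z_1,\xi_0)\le1\) and \(\arg s(z_1,\xi_0)=O(d)\). Lemma~\ref{lem:mono},
applied at \(z_1\), gives \(f\ge(1-2d^\beta)f(\omega_0)\) on the chord
\(\re\omega=4\vartheta\). Seen from \(0\), this chord has harmonic measure at
least \(1-C\vartheta\). Hence \(1=f(0)\ge(1-C\vartheta)f(\omega_0)\).
\end{proof}

\section{The Barrier and the H\"older Estimate}\label{sec:barrier}

Let \(u=u^\eps\) be as in \eqref{eq:guan}, and put
\[
 p=\partial u,\qquad L=u^{i\bar j}\partial_i\partial_{\bar j},\qquad
 \cF=\sum_iu^{i\bar i}\ge n\eps^{-1/n}.
\]
Then \(Lu=n\) and \(Lp=0\). We work in
\(\overline{\Omega_t}\setminus B_r\), where the small radius \(r\) is fixed
before \(\eps\). There \(|Du|+|D^2u|\le C_t\), and
\begin{equation}\label{eq:dbarp}
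 |\partial_Xp|\le C_t|X|,\qquad|\partial_{\bar X}p|\le C_t\sqrt{u_{X\bar X}} .
\end{equation}
At a given point, \(L=\sum\partial_X\partial_{\bar X}\) and
\(\cF=\sum|X|^2\), where \(X\) runs over a basis that is orthonormal for
\((u_{i\bar j})\).

Let \(\Psi\) be a function depending on \(\eps\). We call \(\Psi\) a
\emph{subsolution at \(z_0\)} if there is a \(C^2\) function
\(\varphi\le\Psi\) near \(z_0\) such that, at \(z_0\),
\begin{equation}\label{eq:sub}
 \varphi=\Psi,\qquad L\varphi\ge-C_t\bigl(1+\sqrt\cF+|D\varphi|^2\bigr).
\end{equation}
The constant \(C_t\) must be independent of \(z_0\) and \(\eps\). Since
\(\cF\to\infty\), we have the following \emph{maximum principle}. If \(\psi\) is
smooth, independent of \(\eps\), and \((\psi_{i\bar j})\ge I\), then for small
\(\eps\) the function \(\Psi+\psi\) has no local maximum at a point where
\(\Psi\) is a subsolution.

Fix \(b\in(0,1/8]\), and put
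\[
 k=1-2b,\qquad \delta_*=\eta^{\beta/2},\qquad \nu=b\beta\gamma/4,\qquad
 Y=\min(y,1)/d .
\]
Let \(d_1>0\) be small depending on \(b\). Choose \(d_2<d_1\) such that
\begin{equation}\label{eq:d2}
 \sup_{\{d\le d_2\}}y\le\tfrac13\min_{\{d=d_1\}}y .
\end{equation}
By \eqref{eq:basic}, \(d_2\) can be taken independent of \(t\) and as small as
we like. From now on \(C\) and \(c\) may depend on \(b,d_1,d_2\). They do not
depend on \(r\), nor on the parameter \(\kappa\in(0,d_2/2)\) used below.

For \((z,\xi)\in\cC_0(1/2)\) with \(\kappa\le d\le d_1\), define
\begin{gather*}
 G=(1-\delta)u(z)-u(z+h\xi),\qquad
 v=h^{-k}G^{1-b}\bigl(1+\delta_*^2/\delta^2\bigr)^b,\\
 V(z,\xi)=\min\{v:\ 0<h\le d/|s|,\ \ 3d^\beta\le\delta\le1\}.
\end{gather*}

\begin{lemma}\label{lem:V}
For small \(\eps\), the function \(V\) is continuous, is positively homogeneous
of degree \(k\) in \(\xi\), and satisfies
\begin{equation}\label{eq:Vbound}
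 c\,d^{2b}\,Y^k|\xi|^k\le V\le CY^k|\xi|^k .
\end{equation}
Let \(|\xi|=1\) and \(\kappa<d<d_1\), and fix a minimizing pair
\((h,\delta)\). Along each curve of Lemma~\ref{lem:curve} we have \(V\le v\)
near \(\zeta=0\), and at \(\zeta=0\)
\begin{equation}\label{eq:Vsuper}
 |v_\zeta|\le C_t,\qquad v_\zz\le C_t\,u_{X\bar X}.
\end{equation}
\end{lemma}

\begin{proof}
Take \(\eps\) so small that \(|u-g|\) is bounded on \(\{d\le d_0\}\) by the
minimum of \(\frac14d^\beta y\) over \(\{\kappa\le d\le d_1\}\). Put
\(\vartheta=h|s|/d\) and \(V_0=y^{1-b}(|s|/d)^k\). By \eqref{eq:lower},
\[
 G\ge(\delta/6+d^\nu\vartheta)\,y>0 .
\]
In particular \(v\to\infty\) as \(h\to0\), and the minimum exists. Since
\(1-b-k=b\), we also get
\[
 v\ge c\,d^\nu V_0\bigl(\vartheta+\delta+\delta_*^2/\delta\bigr)^b .
\]
For \(\vartheta=\delta=\delta_*\), \eqref{eq:upper} gives
\(G\le C\delta_*y\), and so \(v\le C\delta_*^bV_0\). Now
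\(V_0=y^b(y|s|/d)^k\) and \(y\ge cd\), so these two bounds imply
\eqref{eq:Vbound}.

They also show that a minimizing pair satisfies
\[
 \vartheta+\delta+\delta_*^2/\delta\le Cd^{-\nu/b}\delta_*\le C\delta_*^{1/2}.
\]
Thus \(\vartheta<1\), \(\delta<1\) and
\(\delta\ge c\delta_*^{3/2}>3d^\beta\), provided \(d_1\) is small. The pair
therefore remains admissible at nearby points, where \(V\le v\).

When \(|\xi|=1\), the numbers \(h,\delta,G\) lie between \(1/C_t\) and \(C_t\),
and \(Q\le C_t\). This gives the bound for \(v_\zeta\). Along the curve,
\(u(z+h\xi)\) is subharmonic, so \(G_\zz\le u_{X\bar X}\). The function
\(\delta_*^2=\eta^\beta\) is superharmonic. The bound for \(v_\zz\) now follows
from the concavity of the weighted geometric mean.
\end{proof}

We need one more function. For the principal branch, \(\re\omega^k\) is
subharmonic on all of \(\C\). Let \(\chi_0\ge0\) be a radial mollifier on
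\(\C^n\), supported in a small ball that does not depend on \(t\). Set
\[
 \Phi(p,\xi)=-\int_{\C^n}\re\bigl((p+e)\cdot\xi\bigr)^k\,\chi_0(e)\,de .
\]
This function is plurisuperharmonic in \((p,\xi)\), is positively homogeneous of
degree \(k\) in \(\xi\), and satisfies \(|\Phi|\le C(1+|p|)^k|\xi|^k\). It is
smooth for \(\xi\neq0\), since it is a mollification of \(-\re\omega^k\) at
scale \(|\xi|\), evaluated at \(\omega=p\cdot\xi\).

On \(\partial\Omega_t\) we have \(\partial g=-\lambda\,\partial d\) with
\(\lambda\ge c\), and \(\partial g\) is continuous up to the boundary. Take
\(\kappa\) small depending on \(t\), and then \(\eps\) small. For \(d=\kappa\)
and \((z,\xi)\in\cC_0(1/2)\), the number \((p+e)\cdot\xi\) then has modulus at
least \(c|p||\xi|\), and its argument is within \(0.6\) of \(\pi\). Since
\(k(\pi-0.6)>\pi/2\), we get
\begin{equation}\label{eq:Phi}
 \Phi(p,\xi)\ge c\,|p|^k|\xi|^k\qquad\text{on }\cC_0(1/2)\cap\{d=\kappa\}.
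\end{equation}
Finally, let
\[
 M=1+\max_{\{d_2\le d\le d_1\}}|Dg| .
\]
At this stage we only know that \(M\le C_t\).

\begin{proposition}\label{prop:barrier}
Let \(\Psi\) be continuous on \(\{d\ge\kappa,\ |z|\ge r\}\), with
\(|\Psi|\le C_t\), and suppose that \(\Psi\le0\) on \(\partial B_r\). The
following statements hold for small \(\eps\).
\begin{itemize}
\item[\textup{(i)}] Suppose that \(\Psi\le0\) on \(\{d=\kappa\}\), and that
\(\Psi\) is a subsolution at each interior point where \(\Psi>\log^+Y+C\). Then
\[
 \Psi\le6b\log(1/\kappa)+C\qquad\text{on }\{d\ge d_2\}.
\]
\item[\textup{(ii)}] Suppose that \eqref{eq:Phi} holds, that
\(\Psi\le\log|p|+C\) on \(\{d=\kappa\}\), and that \(\Psi\) is a subsolution at
each interior point. Then
\[
 \Psi\le2\log M+C\ \text{ on }\{d\ge d_2\},\qquad
 \Psi\le2\log(M+|p|)+C\ \text{ on }\{d\ge d_2/2\}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
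Let \(m=\max_{\{d\ge d_2\}}\Psi^+\). The maximum principle with
\(\psi=|z|^2\) gives
\begin{equation}\label{eq:m}
 m\le\max_{\{d=d_2\}}\Psi^++C .
\end{equation}
Put \(\widetilde\Psi=\Psi+Ku-C_1\), where \(K=m/\min_{\{d=d_1\}}|u|\) and
\(C_1\) is a large constant. Since \(0\le K\le C_t\), the function
\(\widetilde\Psi\) is a subsolution wherever \(\Psi\) is. By \eqref{eq:d2},
\begin{equation}\label{eq:tilde}
 \widetilde\Psi\le0\ \text{ on }\{d=d_1\},\qquad
 \Psi\le\widetilde\Psi+m/2+C_1\ \text{ on }\{d\le d_2\}.
\end{equation}
Let \(\iota=0\) in case (i) and \(\iota=1\) in case (ii). On
\(\cC_0(1/2)\cap\{\kappa\le d\le d_1\}\) consider
\[
 J=\frac{e^{k\widetilde\Psi}\|\xi\|^k-\iota\,\Phi(p,\xi)}{V(z,\xi)} .
\]
It is homogeneous of degree zero in \(\xi\). So it attains its maximum
\(J_0\le C_t\) at some point \((z_0,\xi_0)\) with \(|\xi_0|=1\).

We claim that \(\Psi\) is not a subsolution at \(z_0\) if \(J_0>0\) and
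\(\kappa<d(z_0)<d_1\). Suppose that it is, and let \(\varphi\) be as in
\eqref{eq:sub} for \(\widetilde\Psi\). Along each curve of
Lemma~\ref{lem:curve} through \((z_0,\xi_0)\),
\begin{equation}\label{eq:touch}
 k\varphi+k\log\|\xi\|\le\log(\iota\Phi+J_0v),
\end{equation}
with equality at \(\zeta=0\). In particular \(\iota\Phi+J_0v\ge1/C_t\) there.
Comparing first derivatives for all unit \(X\) gives \(|D\varphi|\le C_t\).
Since \(\Phi\) is plurisuperharmonic, \eqref{eq:dbarp} gives
\[
 \Phi_\zz\le2\re\sum_j\Phi_{p_j}u_{jX\bar X}+C_t\sqrt{u_{X\bar X}} .
\]
Now compare second derivatives in \eqref{eq:touch}, using \eqref{eq:curve} and
\eqref{eq:Vsuper}. By homogeneity, we obtain for all \(X\in\C^n\)
\[
 \varphi_{X\bar X}+|X|^2\le\re\sum_jc_ju_{jX\bar X}+C_t|X|\sqrt{u_{X\bar X}},
\]
where the \(c_j\) do not depend on \(X\). Sum over a basis orthonormal for
\((u_{i\bar j})\) and use \(Lp=0\). We get
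\(L\varphi\le-\cF+C_t\sqrt\cF\), which contradicts \eqref{eq:sub} for small
\(\eps\). The claim follows.

In case (i), the claim and the boundary conditions show that
\(\widetilde\Psi(z_0)\le\log^+Y(z_0)+C\). By \eqref{eq:Vbound},
\(J_0\le C\kappa^{-2b}\). Evaluating \(J\) at \((z,N)\), we find
\(k\widetilde\Psi\le2b\log(1/\kappa)+C\) on \(\{d=d_2\}\). By \eqref{eq:m} and
\eqref{eq:tilde},
\[
 m\le\frac{2b}k\log\frac1\kappa+\frac m2+C .
\]
Since \(k\ge3/4\), this proves (i).

In case (ii), \eqref{eq:Phi} gives \(J\le0\) on \(\{d=\kappa\}\) if \(C_1\) is
large. On \(\{d=d_1\}\) we have \(J\le CM^k\). By the claim, \(J_0\le CM^k\).
Evaluating \(J\) at \((z,N)\) now gives
\[
 \widetilde\Psi\le\log(M+|p|)+C\qquad\text{on }\{d_2/2\le d\le d_2\}.
\]
As before, it follows that \(m\le2\log M+C\). The remaining bound follows from
\eqref{eq:tilde}.
\end{proof}

Part (i) gives an interior H\"older estimate with exponent close to one. We
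state it in the form that we need.

\begin{proposition}\label{prop:holder}
For \(0<h\le c\), \(d_2\le d(z)\le d_1\) and \(z'\in\Omega_t\),
\[
 g(z')-g(z)\le h+Ch^{-2b/\gamma}|z'-z| .
\]
\end{proposition}

\begin{proof}
Let \(\kappa=c\,h^{1/(4\gamma)}\), so that \(|u|\le h\) on \(\{d=\kappa\}\) by
\eqref{eq:basic}. Define
\[
 \Psi(z)=2u(z)+\log^+\sup_{z'\in\overline{\Omega_t}\setminus B_\eps}
 \frac{u(z')-u(z)-h}{|z'-z|}.
\]
Then \(\Psi\le0\) on \(\{d=\kappa\}\). By \eqref{eq:guan}, the supremum is at
most \(C_t|z|^{-3/2}\), with \(C_t\) independent of \(r\). So \(\Psi\le0\) on
\(\partial B_r\) if \(r\) is small, and \(|\Psi|\le C_t\).

Suppose that \(\Psi(z_0)>\log^+Y(z_0)+C\) at an interior point, with \(C\)
large. Then the supremum exceeds \(1\). It is attained at a point
\(z'\notin\partial\Omega_t\), because boundary points contribute at most
\(C|u|/d\). Since \(u(z')>u(z_0)+h\), we have \(|z'|\ge1/C_t>\eps\) and
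\(|z'-z_0|\ge1/C_t\). For a complex affine function \(f\) vanishing at
\(z_0\), put
\[
 \omega(z)=e^{f(z)}(z'-z_0),\qquad U(z)=u(z+\omega(z))-u(z)-h .
\]
Then \(U(z_0)\ge1/C_t\). The maximality of \(z'\) gives
\(2p(z')\cdot\omega(z_0)=U(z_0)\ne0\), so we can choose \(f\) with
\(DU(z_0)=0\). Moreover \(LU\ge-n\), and \(\log|\omega|\) is pluriharmonic. Thus
\(\varphi=2u+\log U-\log|\omega|\) satisfies \eqref{eq:sub}.

Proposition~\ref{prop:barrier}(i) gives
\(\Psi\le(2b/\gamma)\log(1/h)+C\) on \(\{d\ge d_2\}\). Let \(\eps\to0\).
\end{proof}

\section{The Real Hessian Estimate}\label{sec:hessian}

Let \(w=w_0-u\), where \(w_0\in(0,1)\) will be chosen depending on \(t\). Write
\[
 D^2u[\xi,\xi]=2\re(u_{ij}\xi_i\xi_j)+2u_{i\bar j}\xi_i\bar\xi_j
\]
for the real second derivative in the direction \(\xi\). Define
\begin{gather*}
 H(\xi,\xi)=|\xi|^2+\frac{|p\cdot\xi|^2}{w^2},\qquad
 \Lambda=\max_{\xi\ne0}\frac{D^2u[\xi,\xi]}{H(\xi,\xi)},\\
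 W=\log(w^2+|p|^2)+\log(1+|p|^2)+6|z|^2,\qquad
 \Psi_0=\log\max\{\Lambda,\,4(1+|p|^2)\}+W .
\end{gather*}

\begin{lemma}\label{lem:hess}
The function \(\Psi_0\) is a subsolution at every point \(z_0\) of
\(\Omega_t\setminus\overline{B_r}\).
\end{lemma}

\begin{proof}
We compute at \(z_0\). Sums are over a basis \(X\) that is orthonormal for
\((u_{i\bar j})\), and a dot denotes \(\partial_X\). We write \(\cE\) for any
term bounded by \(C_t(1+\sqrt\cF)\). By \eqref{eq:dbarp}, the terms containing
\(\partial_{\bar X}p\) below are of this kind.

Write \(w=|f|e^{-\phi}\), where \(f\) is the exponential of a complex affine
function and \(\phi(z_0)=0\), \(D\phi(z_0)=0\). Put \(P=p/f\). Then
\(LP=\cE\), \(L\phi=\sum|P\cdot X|^2+\cE\), and
\[
 H(\xi,\xi)=|\xi|^2+e^{2\phi}|P\cdot\xi|^2,\qquad
 w^2+|p|^2=|f|^2\bigl(e^{-2\phi}+|P|^2\bigr).
\]
Set
\[
 \Gamma=\frac1{1+|P|^2}\Bigl(|\dot P|^2
 -\frac{|\langle\dot P,P\rangle|^2}{1+|P|^2}\Bigr)\ge0 .
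\]
Direct differentiation gives
\begin{align*}
 L\log(w^2+|p|^2)&=\sum\Bigl(\Gamma-\frac{2|P\cdot X|^2}{1+|P|^2}\Bigr)+\cE
 \ge\sum\Gamma-2\cF+\cE,\\
 L\log(1+|p|^2)&\ge\sum\frac{|\dot p|^2}{(1+|p|^2)^2}+\cE .
\end{align*}
Therefore
\begin{equation}\label{eq:LW}
 LW\ge\sum\Gamma+\sum\frac{|\dot p|^2}{(1+|p|^2)^2}+4\cF+\cE .
\end{equation}
If \(\Lambda\le4(1+|p|^2)\) at \(z_0\), take
\(\varphi=\log(4+4|p|^2)+W\).

Assume now that \(\Lambda>4(1+|p|^2)\). Let \(\xi_0\) be a maximizing vector
with \(H(\xi_0,\xi_0)=1\). Then
\begin{equation}\label{eq:eigen}
 D^2u[\xi_0,Z]=\Lambda\re H(\xi_0,Z)\qquad\text{for all }Z\in\C^n .
\end{equation}
Extend \(\xi_0\) to the complex affine vector field \(\xi(z)\) determined by
\[
 \dot\xi=-\frac{\dot P\cdot\xi_0}{1+|P|^2}\,\overline P .
\]
For this field,
\[
 |\dot\xi|^2+|P\cdot\dot\xi+\dot P\cdot\xi_0|^2
 =\frac{|\dot P\cdot\xi_0|^2}{1+|P|^2}\le\Gamma,
\]
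by the Cauchy--Schwarz inequality for the form \(H\). Hence
\begin{equation}\label{eq:LH}
 L\log H(\xi,\xi)\le\sum\Gamma+2\sum|P\cdot X|^2|P\cdot\xi_0|^2+\cE .
\end{equation}
To estimate the second sum, take \(Z=e^{i\theta}X\) in \eqref{eq:eigen}. This
gives \(\Lambda|H(\xi_0,X)|\le2|\dot p|+C_t\). Since
\(H(\xi_0,X)=\langle\xi_0,X\rangle+(P\cdot\xi_0)\overline{P\cdot X}\), we get
\[
 |P\cdot X|\,|P\cdot\xi_0|\le|X|+2|\dot p|/\Lambda+C_t .
\]
The second term on the right of \eqref{eq:LH} is thus at most
\(4\cF+16\sum|\dot p|^2/\Lambda^2+\cE\). With \eqref{eq:LW}, this yields
\begin{equation}\label{eq:WH}
 L\bigl(W-\log H(\xi,\xi)\bigr)\ge\cE .
\end{equation}

Put \(\varphi=\log D^2u[\xi,\xi]-\log H(\xi,\xi)+W\). It touches \(\Psi_0\) from
below at \(z_0\). We modify \(\xi(z)\) by adding \(f_1(z)\xi_0\), where \(f_1\)
is complex affine and \(f_1(z_0)=0\). Up to a holomorphic quadratic term this
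multiplies \(\xi\) by \(1+f_1\), so \eqref{eq:WH} is unchanged. By
\eqref{eq:eigen}, both \(\log D^2u[\xi,\xi]\) and \(\log H(\xi,\xi)\) change by
\(2\re f_1\) to first order, and so \(D\varphi(z_0)\) is unchanged. Choose
\(f_1\) so that \(D^2u[\xi,\xi]\) has zero gradient at \(z_0\). Since the
gradients of \(W\) and of the original \(\log H(\xi,\xi)\) are bounded by
\(C_t\), we now have
\[
 \xi(z)=\xi_0+B(z-z_0),\qquad\|B\|\le C_t(1+|D\varphi|).
\]

Finally we take a second variation, as in \cite[Section 3]{GMYZ}. For small real
\(\tau\), the function \(u_\tau(z)=u(z+\tau\xi(z))\) satisfies
\[
 \log\det\bigl((u_\tau)_{i\bar j}\bigr)=\log\eps+2\log|\det(I+\tau B)| .
\]
Differentiate twice at \(\tau=0\). The concavity of \(\log\det\) gives
\(L(D^2u[\xi,\xi])\ge-2\re\tr B^2\). At \(z_0\) the function
\(D^2u[\xi,\xi]\) has value \(\Lambda\ge4\) and zero gradient. So
\[
 L\log D^2u[\xi,\xi]\ge-C_t(1+|D\varphi|^2),
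\]
and \eqref{eq:sub} follows from \eqref{eq:WH}.
\end{proof}

\begin{proposition}\label{prop:hess}
For small \(r\) and then small \(\eps\),
\begin{align}
 |D^2u|&\le C(M+|Du|)^{12}&&\text{on }\{d_2/2\le d\le2d_1\},\label{eq:H1}\\
 |Du|+|D^2u|&\le CM^{12}|z|^{-12}&&\text{on }\{d\ge d_2,\ |z|\ge r\}.
 \label{eq:H2}
\end{align}
\end{proposition}

\begin{proof}
On \(\partial\Omega_t\) we have \(w=w_0\) and \(p=-\lambda\,\partial d\), with
\(\lambda\ge c\) for small \(\eps\). The vector \(\xi'=\xi-sN\) is tangent to
the boundary, so \(D^2u[\xi',\xi']=-\lambda D^2d[\xi',\xi']\). With
\eqref{eq:guan}, this gives
\[
 D^2u[\xi,\xi]\le C\lambda|\xi|^2+C_t|s|^2\le C\lambda H(\xi,\xi),
\]
provided \(w_0\) is small. Hence \(\Psi_0\le6\log|p|+C\) on
\(\partial\Omega_t\). On \(\partial B_r\), \eqref{eq:guan} gives
\(\Psi_0\le6\log(1/r)+C_t\), with \(C_t\) independent of \(r\). Put
\[
 \Psi=\tfrac16\Psi_0+2u .
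\]
By Lemma~\ref{lem:hess}, \(\Psi\) is a subsolution. It satisfies
\(|\Psi|\le C_t\) and \(\Psi\le\log|p|+C\) on \(\partial\Omega_t\). For small
\(r\) it is nonpositive on \(\partial B_r\).

We transfer the boundary inequality to \(\{d=\kappa\}\). Choose a smooth
function on \(\overline{\Omega_t}\) that is within \(1\) of \(\log|Dg|\) on the
boundary. Subtract from it a large multiple of a strictly plurisubharmonic
defining function of \(\Omega_t\). The result \(S\) is independent of \(\eps\),
has \((-S_{i\bar j})\ge I\), and is nonnegative on \(\partial B_r\). By the
maximum principle, \(\Psi\le S+C\). Since \(Dg\) is continuous up to the
boundary, we get \(\Psi\le\log|p|+C\) on \(\{d=\kappa\}\), if \(\kappa\) is
small depending on \(t\) and \(r\).

Proposition~\ref{prop:barrier}(ii) now applies. On \(\{d\ge d_2/2\}\) we have
\(w\ge c\) and \(u\ge\log|z|-C\). Also, by the definition of \(\Psi_0\),
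\[
 |p|^2\le w^{-2}e^{\Psi_0},\qquad D^2u[\xi,\xi]\le w^{-2}e^{\Psi_0}|\xi|^2 .
\]
Because \(\Delta u\ge0\), an upper bound for the eigenvalues of \(D^2u\) gives
a two-sided bound. This proves \eqref{eq:H1} and \eqref{eq:H2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Take \(b=\gamma/30\), and take \(d_2\) so small that
\(\Sigma\subset\{d>d_2\}\) for all small \(t\). We first bound \(M\). Choose
\(z_*\) in \(\{d_2\le d\le d_1\}\) with \(|Dg(z_*)|=M-1\). Letting \(\eps\to0\)
in \eqref{eq:H1} gives the same inequality for \(g\). It implies that
\(|Dg-Dg(z_*)|\le1\) on the ball of radius \(h=cM^{-12}\) about \(z_*\). Move
from \(z_*\) a distance \(h\) in the direction of the gradient.
Proposition~\ref{prop:holder} gives
\[
 (M-2)h\le h+Ch^{1-2b/\gamma}.
\]
Thus \(M\le3+CM^{4/5}\), and \(M\le C\). By \eqref{eq:H2}, the theorem holds
outside any fixed ball \(B_R\Subset\Omega\). Moreover,
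\(|Du|+|D^2u|\le C\) on \(\partial B_R\) for small \(\eps\).

In \(B_R\) we use the linear vector fields of \cite[Section 3]{GMYZ}. Let \(B\)
be a complex matrix with \(\tr B=0\) and \(\|B\|\le2\). The functions
\(u(e^{\tau B}z)\) solve the same equation as \(u\). Their first and second
\(\tau\)-derivatives at \(0\),
\[
 u_1=Du[Bz],\qquad u_2=D^2u[Bz,Bz]+Du[B^2z],
\]
therefore satisfy \(Lu_1=0\) and \(Lu_2\ge0\). They are bounded by \(C\) on
\(\partial B_R\) and by \(C_t\) on \(\partial B_\eps\). Fix \(\mu>0\). For small
\(\eps\), the functions \(u_j+\mu u\) are negative on \(\partial B_\eps\). Hence
\(u_j\le C-\mu u\) in \(B_R\setminus B_\eps\).

Given \(z\neq0\) and a unit vector \(\xi\), there is such a matrix \(B\) with
\(Bz=|z|\xi\) \cite[Lemma 3.1]{GMYZ}. Using also \(\Delta u\ge0\), we obtain
\[
 |z||Du|+|z|^2|D^2u|\le C(1+\mu|u|)\qquad\text{in }B_R\setminus B_\eps .
\]
Let \(\eps\to0\) and then \(\mu\to0\). This proves Theorem~\ref{thm:uniform},
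and with it Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:azukawa}]
Since \(\Omega\) is bounded and hyperconvex, the upper limit defining
\(A_\Omega\) is a limit \cite{Zwonek}. By Theorem~\ref{thm:main}, the functions
\(\xi\mapsto g_\Omega(\tau\xi)-\log|\tau|\) are bounded in \(C^{1,1}\) on
compact subsets of \(\C^n\setminus\{0\}\) as \(\tau\to0\). Their limit
\(\log A_\Omega\) is therefore locally \(C^{1,1}\). By homogeneity its radial
derivative does not vanish, so \(\{A_\Omega=1\}\) is a \(C^{1,1}\)
hypersurface.
\end{proof}

\end{document}
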